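\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{On the complexity of superrigidity for Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\car}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\UU}{{\mathcal U}}

\begin{document}

\begin{abstract}
We show that no Borel condition on a countable group characterizes superrigidity of its Bernoulli shift. The groups whose Bernoulli shift is cocycle superrigid for the circle form a complete coanalytic set, and the same is true for countable target groups. The groups whose Bernoulli shift is orbit equivalence superrigid, or W$^*$-superrigid, do not form a Borel set either. In particular, vanishing of the first $\ell^2$-Betti number does not imply $\UU_{\rm fin}$-cocycle superrigidity, and no other Borel consequence of $\{\T\}$-cocycle superrigidity does.
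\end{abstract}

\maketitle

\section*{Introduction}

Popa's deformation/rigidity theory showed that for many groups the Bernoulli shift can be recovered from its orbits, and even from its von Neumann algebra. It has been a basic problem ever since to decide for which groups this happens. Before describing what is known we fix some terminology.

Throughout, $(X_0,\mu_0)$ is a fixed standard probability space which is not a single atom, and the \textbf{Bernoulli shift} of a countable group $\G$ is the action $\G\car(X,\mu)=(X_0,\mu_0)^\G$. Given a class $\UU$ of Polish groups, the action is \textbf{$\UU$-cocycle superrigid} if every cocycle with target in $\UU$ is cohomologous to a homomorphism. It is \textbf{OE-superrigid} if every free ergodic measure-preserving action which is orbit equivalent to it is conjugate to it. It is \textbf{W$^*$-superrigid} if the same conclusion follows from an isomorphism of the crossed products. Popa's class $\UU_{\rm fin}$, of closed subgroups of unitary groups of II$_1$ factors, contains the circle $\T$ and all countable groups.

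\medskip
\noindent{\bf Popa's Cocycle Superrigidity Theorem} (\cite{Po07,Po08}). If $\G$ is infinite with property (T), or is the product of a nonamenable group and an infinite group, then all Bernoulli shifts of $\G$ are $\UU_{\rm fin}$-cocycle superrigid.
\medskip

The first result of this kind, for the target $\T$, is due to Popa and Sasyk \cite{PoS}. Peterson and Sinclair \cite{PS} introduced derivations into the subject and enlarged the class of examples. They also found an obstruction: a Bernoulli shift can be $\{\T\}$-cocycle superrigid only if $\beta_1^{(2)}(\G)=0$. They asked whether this condition characterizes $\UU_{\rm fin}$-cocycle superrigidity among nonamenable groups; a version of the question is also due to Popa (see \cite{BTD}). Later work pointed toward a positive answer. Ioana and Tucker-Drob proved cocycle superrigidity for nonamenable inner amenable groups \cite{TD}. Bowen and Tucker-Drob showed that its relative form is, like the vanishing of $\beta_1^{(2)}$, an invariant of measure equivalence \cite{BTD}. W$^*$-superrigidity was established for many of the same groups \cite{Io,IPV,Dr}, and by a recent theorem of Zhao \cite{Zh} it is equivalent to OE-superrigidity for Bernoulli shifts of nonamenable groups.

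In this paper we show that the answer is negative, and that for the circle and for countable targets no other Borel condition can take the place of $\beta_1^{(2)}(\G)=0$. We regard the countably infinite groups as a standard Borel space $\GG$.

\begin{thm}\label{thm:main}
The set of groups $\G\in\GG$ whose Bernoulli shift is $\UU$-cocycle superrigid is complete coanalytic, both when $\UU=\{\T\}$ and when $\UU$ is the class of countable groups. The sets of groups whose Bernoulli shift is OE-superrigid, or W$^*$-superrigid, are coanalytic-hard. In particular, none of these four sets is Borel, or even analytic.
\end{thm}

This is an impossibility theorem in the sense of Foreman, Rudolph and Weiss \cite{FRW}. It rules out every criterion which is built from the multiplication table of the group by countably many limits and countable quantifiers. We obtain it from two constructions of groups out of trees. Recall that a tree $T\subset\N^{<\N}$ is \textbf{well-founded} if it has no infinite branch.

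\begin{thm}\label{thm:circle}
There is a Borel assignment $T\mapsto\G_T$ of nonamenable countable groups to trees such that $\beta_1^{(2)}(\G_T)=0$ for every $T$, and the Bernoulli shift of $\G_T$ is $\{\T\}$-cocycle superrigid if and only if $T$ is well-founded.
\end{thm}

Any tree with an infinite branch thus answers the question from \cite{PS}. More generally, the necessary condition found there cannot be strengthened to a sufficient one.

\begin{cor}\label{cor:ufin}
Let $\mathcal B\subset\GG$ be a Borel set containing every group whose Bernoulli shift is $\{\T\}$-cocycle superrigid. Then $\mathcal B$ contains a nonamenable group with $\beta_1^{(2)}=0$ whose Bernoulli shift is not $\UU_{\rm fin}$-cocycle superrigid.
\end{cor}

For countable targets the same phenomenon occurs at the opposite value of the Betti number.

\begin{thm}\label{thm:discrete}
There is a Borel assignment $T\mapsto\G_T$ of torsion-free countable groups to trees such that $\beta_1^{(2)}(\G_T)=\infty$ for every $T$, and the following are equivalent:
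\begin{enumerate}
\item $T$ is well-founded;
\item the Bernoulli shift of $\G_T$ is cocycle superrigid for countable targets;
\item the Bernoulli shift of $\G_T$ is OE-superrigid;
\item the Bernoulli shift of $\G_T$ is W$^*$-superrigid.
\end{enumerate}
\end{thm}

The proofs use the deformation of the Bernoulli shift which resamples each coordinate with probability $\tau$. We show that a long generic word amplifies the sensitivity of a cocycle to this noise. An infinite chain of such words therefore forces certain generators to have constant cocycle values, since otherwise the first element of the chain could not be measurable. A finite piece of the chain forces nothing. The tree is used to cut the chains, and an infinite branch cuts enough of them for a nontrivial cocycle to survive. In Theorem \ref{thm:circle} this cocycle has no counterpart in $\ell^2$-cohomology. It comes from a nonabelian version of the fact that a lacunary line is nearly dense in a torus.

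Several ingredients have well-known antecedents. The use of continuity in $\tau$ is the overlap gap argument of Gamarnik and Sudan \cite{GS}. The splitting in Lemma \ref{lem:orth} is that of Powers \cite{Pow}. Inequality (\ref{eq:entropy}) is a form of the entropy inequality for factors of i.i.d.\ processes on trees \cite{Bo,BGH,CHV}.

We point out two limitations. We do not determine whether $\UU_{\rm fin}$-cocycle superrigidity is itself a Borel property; Corollary \ref{cor:ufin} is what our method gives for that class. Also, our groups are not finitely generated.

\section{Preliminaries}

\subsection{Cocycles and noise}
Let $G$ be either $\T=\R/\Z$ with its usual metric, or a countable group with the $\{0,1\}$-valued metric. We write $\T$ additively and denote by $|a|_\T$ the distance from $a\in\R$ to $\Z$. Let $\sigma$ denote the action of $\G$ on functions. A \textbf{cocycle} is a map $w:\G\to L^0(X,G)$ with $w_{gh}=w_g\sigma_g(w_h)$. It \textbf{untwists} if $w_g=u^{-1}\varphi(g)\sigma_g(u)$ for some $u\in L^0(X,G)$ and some homomorphism $\varphi:\G\to G$.

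We will use the following consequence of weak mixing. Suppose that $u\in L^0(X,G)$ satisfies $\sigma_g(u)=a_gub_g$, with constants $a_g,b_g\in G$, for all $g$ in an infinite subgroup. Then $u$ is constant. Indeed, if $G=\T$ then $e^{2\pi iu}$ is an eigenfunction, and if $G$ is countable then the finitely many level sets of $u$ of maximal measure are permuted.

Let $\Omega_0$ be the Wiener space of Brownian motion on $[0,1]$, and let $\G\car\Omega=\Omega_0^\G$ be the shift. Fix a measure-preserving map $\Omega_0\to X_0\times X_0\times[0,1]$ and apply it at each site $v\in\G$ to obtain independent variables $x_v,x_v',u_v$. For $\tau\in[0,1]$ put $x^\tau_v=x_v'$ if $u_v\le\tau$, and $x_v^\tau=x_v$ otherwise. Both $x$ and $x^\tau$ are equivariant maps $\Omega\to X$ with law $\mu$, and the pair $(x,x^\tau)$ is exchangeable. For $f\in L^0(X,G)$ define
$$
d_\tau(f)=\big\|\operatorname{dist}(f(x),f(x^\tau))\big\|_{L^2(\Omega)}.
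$$
Then $d_\tau(ff')\le d_\tau(f)+d_\tau(f')$, and $d_\tau$ is unchanged by $\sigma_g$ and by multiplication by constants. Approximating $f$ by functions of finitely many coordinates shows that $d_\tau(f)$ is continuous in $\tau$, with $d_0(f)=0$. If $d_\tau(f)=0$ for some $\tau>0$ then $f$ is constant, since the associated Markov operator on $L^2(X)$ fixes only the constants.

Let $(\beta_v)_{v\in\G}$ be the coordinate Brownian motions. By the It\^o representation theorem \cite[Chapter V]{RY}, each real $f\in L^2_0(\Omega)$ is uniquely of the form $\sum_v\int_0^1\xi_v\,d\beta_v$ with $\xi$ predictable. For $Y\subset\G$ set
$$
P_Yf=\sum_{v\in Y}\int_0^1\xi_v\,d\beta_v .
$$
This is a projection-valued measure on $\G$, acting on $L^2_0(\Omega)$, and $\sigma_gP_Y\sigma_g^{-1}=P_{gY}$.

\subsection{Words}\label{sec:words}
Fix an integer $m\ge1$. For $n\ge1$ let $B_n$ be cyclic of order $m$, let $F_n$ be a copy of $\F_\infty$ with a fixed basis, and put
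$$
H=\bigoplus_{n\ge1}(B_n*F_n),\qquad A_n=B_1\times\dots\times B_n,\qquad A_0=\{e\}.
$$
From now on, except in Section \ref{sec:borel}, $\G$ is a countable group containing $H$ and equipped with a retraction $\rho:\G\to H$. An element has \textbf{level $n$} if it lies in $\ker\rho$ and commutes with $A_n$.

A cocycle is \textbf{normalized} if $w_h$ is constant for each $h\in H$. The restriction of the Bernoulli shift to $H$ is again a Bernoulli shift, so by Popa's theorem every cocycle is cohomologous to a normalized one. If $w$ is normalized and $\T$-valued, and $z$ has level $n$, then $w_z$ is $A_n$-invariant.

\begin{defn}
An \textbf{$n$-word} in variables $z_1,\dots,z_s$ is an expression
$$
W=\prod_{j=1}^Nh_jz_{l(j)}h_j^{-1},
$$
where the $h_j\in H$ commute with $A_n$. We put $|W|=N$. The $n$-word is \textbf{free of multiplicity $L$} if the $h_j$ are distinct basis elements of $F_{n+1}$ and each variable occurs exactly $L$ times.
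\end{defn}

Substitute elements of level $n$ for the variables, and set
$$
p_j=\Big(\prod_{i<j}h_iz_{l(i)}h_i^{-1}\Big)h_j.
$$
Then $W$ has level $n$, each $p_j$ commutes with $A_n$, and $\rho(p_j)=h_j$. For a normalized cocycle we have
\begin{equation}\label{eq:word}
w_W=\prod_{j=1}^Nw_{h_j}\,\sigma_{p_j}(w_{z_{l(j)}})\,w_{h_j}^{-1}.
\end{equation}

Suppose that $W$ is free. Let $Y_j^\pm$ be the set of $v\in\G$ such that the component of $\rho(v)$ in $B_{n+1}*F_{n+1}$, written in reduced form, begins with the letter $h_j^{\pm1}$. Then
\begin{equation}\label{eq:pingpong}
p_j(\G\setminus Y_j^-)=Y_j^+,\quad\text{and the sets }bY_j^\pm\ (b\in B_{n+1},\ 1\le j\le N)\text{ are pairwise disjoint.}
\end{equation}

\subsection{The space of groups}\label{sec:borel}
Let $\GG$ be the standard Borel space of group laws on $\N$. A subset of a standard Borel space is \textbf{coanalytic-hard} if every coanalytic set is its preimage under some Borel map. It is \textbf{complete coanalytic} if in addition it is coanalytic. A coanalytic-hard set is not analytic. All our trees contain the empty sequence, and the well-founded ones form a complete coanalytic set \cite[Theorem 27.1]{Ke}.

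\begin{lem}\label{lem:coanalytic}
The first two sets in Theorem \ref{thm:main} are coanalytic.
\end{lem}

\begin{proof}
The space $X=X_0^\N$ does not depend on $\G\in\GG$, and the shift depends on $\G$ in a Borel way. It is enough to consider infinite countable targets, since a finite group $\Lambda$ is a retract of $\Lambda\times\Z$. The triples $(\G,\Lambda,w)$, with $\Lambda\in\GG$ and $w$ a $\Lambda$-valued cocycle, form a Borel set. Those for which $w$ untwists are the image of the Borel map
$$
(\G,\Lambda,\varphi,u)\mapsto\big(\G,\Lambda,(u^{-1}\varphi(g)\sigma_g(u))_g\big).
$$
If $(\varphi,u)$ and $(\varphi',u')$ give the same cocycle, then $u'u^{-1}$ is constant by weak mixing. Hence this map is countable-to-one, and its image is Borel by the Lusin--Novikov theorem \cite[Theorem 18.10]{Ke}. Superrigidity is obtained by quantifying universally over $(\Lambda,w)$, so it is coanalytic. For the target $\T$ we argue in the same way, with $u$ restricted to a Borel transversal for the cosets of the constants.
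\end{proof}

\section{Deformations of long words}

In this section we show that a free word is more sensitive to noise than its letters. In the first case below it is essential that the threshold does not depend on the length of the word.

\begin{thm}\label{thm:expand}
Let $W$ be a free $n$-word of multiplicity $L$ in at most three elements $z_l$ of level $n+1$. Let $w$ be a normalized $G$-valued cocycle, and put $V=L\sum_ld_\tau(w_{z_l})^2$. Then
$$
V\le v_0\quad\Longrightarrow\quad d_\tau(w_W)^2\ge V/4
$$
in each of the following cases:
\begin{enumerate}
\item $G=\T$ and $m=m_0$, where $m_0\ge3$ and $v_0>0$ are absolute constants;
\item $G$ is countable and $L\ge4$, where $v_0>0$ depends only on $L$.
\end{enumerate}
\end{thm}

\subsection{The circle}
For a family $f=(f_l)$ of real functions on $\Omega$, write
$$
f^j=\sigma_{p_j}(f_{l(j)}),\qquad S_f=\sum_jf^j,\qquad V_f=L\sum_l\|f_l\|_2^2.
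$$
Assume $m\ge3$ and set $\gamma=\sqrt{3/m}$.

\begin{lem}\label{lem:orth}
Suppose that the $f_l\in L^2(\Omega)$ are $B_{n+1}$-invariant.
\begin{enumerate}
\item If they have mean zero, then $S_f'=\sum_jP_{Y_j^+}f^j$ satisfies
$$
(1-1/m)V_f\le\|S_f'\|_2^2\le V_f,\qquad\|S_f-S_f'\|_2^2\le\gamma^2V_f.
$$
\item In general, $\sum_{j\ne j'}\E[f^jf^{j'}]\le\big(L\sum_l\E f_l\big)^2+3\gamma V_f$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:pingpong}) we have $f^j=P_{Y_j^+}f^j+\sigma_{p_j}P_{Y_j^-}f_{l(j)}$. By invariance, $\|P_{bY}f_l\|_2=\|P_Yf_l\|_2$ for $b\in B_{n+1}$, and so $\sum_j\|P_{Y_j^-}f_l\|_2^2\le\|f_l\|_2^2/m$. The terms of $S_f'$ are orthogonal, which gives the first estimate. The second follows from the Cauchy--Schwarz inequality, since $N\le3L$.

Applying (1) to the functions $f_l-\E f_l$ gives $\E S_f^2\le(L\sum_l\E f_l)^2+(1+\gamma)^2V_f$. Subtracting the diagonal terms, whose sum is $V_f$, gives (2).
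\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expand} (1)]
If no choice of $m_0$ and $v_0$ works, there is a sequence of examples with $m\to\infty$, $0<V\to0$, and $d_\tau(w_W)^2<V/4$. All limits below are taken along this sequence.

Let $\Delta_l:\Omega\to(-1/2,1/2]$ be the lift of $w_{z_l}(x)-w_{z_l}(x^\tau)$. These functions are $B_{n+1}$-invariant and $V_\Delta=V$. By (\ref{eq:word}), $d_\tau(w_W)^2=\E|S_\Delta|_\T^2$.

Choose $\lambda\to0$, with $1/\lambda$ an integer, so slowly that $\gamma+V=o(\lambda^{3/\lambda})$. For some $\theta\in\{\lambda,\lambda^2,\dots,\lambda^{1/\lambda}\}$, the values with $\lambda\theta<|\Delta_l|\le\theta$ contribute at most $\lambda V$ to $V$. Note that $\gamma+V=o(\theta^3)$. Write $\Delta_l=a_l+b_l+c_l$ according to whether $|\Delta_l|$ lies in $[0,\lambda\theta]$, in $(\lambda\theta,\theta]$, or in $(\theta,1/2]$. Then $V_b=o(V)$ and $V_a+V_c=V-o(V)$. By exchangeability, $a_l$ and $b_l$ have mean zero. Setting $S=S_a'$, Lemma \ref{lem:orth} gives
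$$
\|S_\Delta-(S+S_c)\|_2^2=o(V),\qquad\|S\|_2^2=V_a-o(V).
$$
To reach a contradiction it therefore suffices to show that
\begin{equation}\label{eq:goal}
\E|S+S_c|_\T^2\ge V_a+V_c-o(V).
\end{equation}

We first bound the fourth moment of $S$. Let $Q_l(t)$ be the quadratic variation of the Brownian martingale with terminal value $a_l$, and let $q_l=Q_l(1)$. Then $q_l$ is $B_{n+1}$-invariant and $\E q_l=\|a_l\|_2^2$. The martingale is bounded by $\lambda\theta$, so the conditional expectation of $Q_l(1)-Q_l(t)$ at time $t$ is at most $\lambda^2\theta^2$. Hence
$$
\E q_l^2=2\,\E\int_0^1(Q_l(1)-Q_l(t))\,dQ_l(t)\le2\lambda^2\theta^2\,\E q_l.
$$
The terms of $S$ are integrals against disjoint sets of Brownian motions, so the quadratic variation of $S$ is at most $S_q$. By the Burkholder--Davis--Gundy inequality \cite[Chapter IV]{RY} and Lemma \ref{lem:orth} (2), there is an absolute constant $C$ with
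$$
\E S^4\le C\,\E S_q^2\le C\big(V^2+8\lambda^2\theta^2V\big)=o(\theta^2V).
$$
Let $\nu$ be the number of $j$ with $c^j\ne0$. Then $\PP(\nu\ge1)\le V/\theta^2$, and it follows that
\begin{equation}\label{eq:small}
\E[S^21_{\nu\ge1}]=o(V),\qquad\E[S^21_{|S|>1/2}]=o(V).
\end{equation}

Next, since $L\sum_l\E|c_l|\le V/\theta$, Lemma \ref{lem:orth} (2) applied to $|c_l|$ gives
\begin{equation}\label{eq:large}
\sum_j\E[(c^j)^21_{\nu\ge2}]\le\theta^{-1}\sum_{j\ne j'}\E|c^jc^{j'}|\le\theta^{-1}\big(V^2/\theta^2+3\gamma V\big)=o(V).
\end{equation}

On $\{\nu=0\}$ we have $S_c=0$, so by (\ref{eq:small}) this event contributes $V_a-o(V)$ to the left side of (\ref{eq:goal}). On $\{\nu=1\}$ we have $|S_c|_\T^2=\sum_j(c^j)^2$, so by (\ref{eq:small}) and (\ref{eq:large}) this event contributes $V_c-o(V)$. This proves (\ref{eq:goal}).
\end{proof}

\subsection{Countable targets}
Here we have no invariance to exploit, and we use entropy instead.

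\begin{proof}[Proof of Theorem \ref{thm:expand} (2)]
Let $h$ denote Shannon entropy. We claim that for any functions $f_l:\Omega\to\{0,1\}$,
\begin{equation}\label{eq:entropy}
h(f^1,\dots,f^N)\ge(L-1)\sum_lh(f_l).
\end{equation}
By continuity we may assume that the $f_l$ depend on finitely many sites. Order $\G$ by auxiliary independent uniform labels. For a finite-valued function $\phi$ of finitely many sites, let $I_v(\phi)\ge0$ be the mutual information of $\phi$ and the coordinate at $v$, conditioned on the order and on the coordinates which precede $v$. The chain rule gives $\sum_vI_v(\phi)=h(\phi)$. We also have $I_{gv}(\sigma_g\phi)=I_v(\phi)$, and $I_v(\psi)\le I_v(\phi)$ whenever $\psi$ is a function of $\phi$. Using (\ref{eq:pingpong}) we obtain
\begin{align*}
h(f^1,\dots,f^N)&\ge\sum_j\sum_{v\in Y_j^+}I_v(f^j)\\
&=\sum_j\Big(h(f_{l(j)})-\sum_{v\in Y_j^-}I_v(f_{l(j)})\Big)\ge(L-1)\sum_lh(f_l).
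\end{align*}

Now let $f_l$ be the indicator of the event $w_{z_l}(x)\ne w_{z_l}(x^\tau)$. Put $\epsilon=\sum_l\E f_l=V/L$, which we may assume is positive. Let $\nu=\sum_jf^j$ and $\pi=\PP(\nu\ge1)\le L\epsilon$. Write $h_2$ for the binary entropy function, and choose $v_0\le1/2$ so that $V\le v_0$ implies $h_2(\epsilon)>6L^2\epsilon$. By (\ref{eq:entropy}) and the concavity of $h_2$,
$$
(L-1)h_2(\epsilon)\le h(f^1,\dots,f^N)\le h_2(\pi)+3L^2\epsilon.
$$
If $\pi\le(L-3/2)\epsilon$ then $h_2(\pi)\le(L-3/2)h_2(\epsilon)$, which contradicts the choice of $v_0$. Hence
$$
\PP(\nu=1)\ge2\pi-\E\nu\ge(L-3)\epsilon\ge V/4.
$$
When $\nu=1$, exactly one factor in (\ref{eq:word}) takes different values at $x$ and $x^\tau$, and therefore so does the product.
\end{proof}

\begin{cor}\label{cor:gap}
In either case of Theorem \ref{thm:expand}, let $\kappa=\sqrt{v_0}/2$. If $d_\tau(w_W)<\kappa$ for all $\tau\le\tau_0$, then $d_\tau(w_{z_l})\le2L^{-1/2}d_\tau(w_W)$ for all $l$ and all $\tau\le\tau_0$.
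\end{cor}

\begin{proof}
The quantity $V$ is continuous in $\tau$ and vanishes at $0$. It cannot take the value $v_0$ on $[0,\tau_0]$, since there we would have $d_\tau(w_W)\ge\kappa$. So Theorem \ref{thm:expand} applies on the whole interval.
\end{proof}

\section{Words with nearly dense range}

Let $M_n$ be the group of $A_n$-invariant functions in $L^0(X,\T)$. It is complete for $\|f\|=(\int|f|_\T^2\,d\mu)^{1/2}$, and on tuples we use the maximum. An $n$-word $W$ in elements of level $n$ defines a homomorphism
$$
\partial W:M_n^s\to M_n,\qquad\partial W(f)=\sum_j\sigma_{p_j}(f_{l(j)}),
$$
with $\|\partial W(f)\|\le|W|\,\|f\|$. Equivalently, let the free product of $H$ with the free group on the variables act on $X$ through $\G$. Then $\partial W(f)$ is the value at $W$ of the cocycle which vanishes on $H$ and equals $f_l$ on $z_l$. In particular, $\partial$ respects substitution of words.

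\begin{lem}\label{lem:onto}
Let $W$ be a free $n$-word.
\begin{enumerate}
\item If $W$ has multiplicity $1$ in $R=4m+1$ elements of level $n+1$, then $\partial W$ maps $M_{n+1}^R$ onto $M_n$.
\item If $W$ has multiplicity $L\ge3$ in two elements of level $n$, then each $f\in M_n$ equals $\partial W(\xi)$ for some $\xi\in M_n^2$ with $\|\xi\|\le2L^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We lift $f$ to an $A_n$-invariant function with values in $(-1/2,1/2]$ and solve the equation in real $L^2$. Constants cause no difficulty, so let $E_n\subset L^2_0(\Omega)$ be the space of real $A_n$-invariant functions of $x$ with mean zero. For $\phi\in E_n$, (\ref{eq:pingpong}) gives $\sigma_{p_j}^{-1}\phi=\psi_j+\chi_j$, where
$$
\psi_j=P_{Y_j^-}\sigma_{p_j}^{-1}\phi,\qquad\chi_j=\sigma_{p_j}^{-1}P_{Y_j^+}\phi.
$$
We have $\sum_j\|\chi_j\|_2^2\le\|\phi\|_2^2$, and hence $\sum_j\|\psi_j\|_2^2\ge(N-1)\|\phi\|_2^2$.

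In case (1), the adjoint of $\partial W:E_{n+1}^R\to E_n$ is $\phi\mapsto(e\,\sigma_{p_j}^{-1}\phi)_j$, where $e$ is the average over $B_{n+1}$. The translates of $\psi_j$ under $B_{n+1}$ are orthogonal, so $\|e\psi_j\|_2^2=\|\psi_j\|_2^2/m$. The adjoint is therefore bounded below by $\sqrt{(R-1)/m}-1=1$, and $\partial W$ is onto.

In case (2), the adjoint of $\partial W:E_n^2\to E_n$ is $\phi\mapsto(\sum_{l(j)=l}\sigma_{p_j}^{-1}\phi)_{l=1,2}$. The $\psi_j$ are orthogonal, and the $\chi_j$ contribute a vector of norm at most $\sqrt L\,\|\phi\|_2$. So the adjoint is bounded below by $\sqrt{2L-1}-\sqrt L\ge\sqrt L/4$. Thus $\partial W$ has a right inverse of norm at most $4L^{-1/2}$ on $E_n$. It has one on the constants as well, where $\partial W(c,0)=Lc$.
\end{proof}

The next result has no analogue in $\ell^2$-cohomology, where passing from level $n$ to level $n+1$ divides the dimension by $m$.

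\begin{prop}\label{prop:dense}
For every $n\ge0$ and $\eta>0$ there is a pair $U$ of $n$-words in two variables with the following property. For every $(\G,\rho)$ and any two elements of level $n+1$, the set $\partial U(M_{n+1}^2)$ is $\eta$-dense in $M_n^2$.
\end{prop}

\begin{proof}
Let $R$ and $W$ be as in Lemma \ref{lem:onto} (1). Choose integers $3\le L_1<\dots<L_{2R}$ growing so quickly that $4L_a\sum_{b>a}L_b^{-1/2}\le\eta/R$ for each $a$. Let $Z_a$ be a free $(n+1)$-word of multiplicity $L_a$ in the two variables, and set
$$
U=\big(W(Z_1,\dots,Z_R),\,W(Z_{R+1},\dots,Z_{2R})\big).
$$
By Lemma \ref{lem:onto} (1), it suffices to show that for any $f_1,\dots,f_{2R}\in M_{n+1}$ there is $\xi\in M_{n+1}^2$ with $\|\partial Z_a(\xi)-f_a\|\le\eta/R$ for all $a$. Using Lemma \ref{lem:onto} (2), choose $\xi_1,\dots,\xi_{2R}\in M_{n+1}^2$ in turn so that $\partial Z_a(\xi_1+\dots+\xi_a)=f_a$ and $\|\xi_a\|\le2L_a^{-1/2}$. Then $\xi=\sum_a\xi_a$ works, since $|Z_a|=2L_a$.
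\end{proof}

\section{Groups associated to trees}

We give both constructions at once. In the \textbf{circle case} we take $m=m_0$, and in the \textbf{discrete case} we take $m=1$.

\subsection{Blocks}
A \textbf{block} has a \emph{level} $\ell\ge0$, a \emph{precision} $\eta>0$, and a \emph{type} in $\N^{<\N}$. For each $n\ge\ell$ it has a pair of generators $y_{0,n}$, and a single generator $y_{k,n}$ for each $k\ge1$. We call $(y_{k,n})_{n\ge\ell}$ its $k$th \emph{chain}. The first entry of $y_{0,\ell}$ is the \emph{output} of the block, and we denote the output of a block $\alpha$ by $t_\alpha$.

To a block we attach pairs of $n$-words $U_n$, for $n\ge\ell$, and we let $L_{0,n}$ be the larger of the two lengths. In the discrete case $U_n$ is the pair of variables itself, so that $L_{0,n}=1$. In the circle case we choose $U_n$ recursively by Proposition \ref{prop:dense}, with tolerance
$$
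\eta_n=2^{-n-1}\eta\prod_{\ell\le j<n}L_{0,j}^{-1}.
$$
For $k\ge1$ put $L_{k,n}=16L_{k-1,n}^2$. Let $W_{k,n}$ be a free $n$-word of multiplicity $L_{k,n}$ in $y_{k,n+1}$ and the one or two entries of $y_{k-1,n+1}$. In the discrete case $L_{k,n}$ does not depend on $n$.

We start with a root block of level $0$, precision $1/4$, and empty type. A block $\alpha$ of level $\ell$ and type $s$ has a \emph{child} $\alpha(i,k,n)$ for all $k\ge1$, $n\ge\ell$, and $0\le i\le n$. This child has level $n$, type $s^\frown i$, and precision
$$
2^{-n}\prod_{\ell\le j<n}L_{k,j}^{-1}.
$$
Iterating, we get a countable family of blocks with disjoint sets of generators. Nothing so far depends on a tree.

\subsection{The groups}
Given a tree $T$, let $\G_T$ be generated by $H$ and the generators of all blocks whose type lies in $T$. For each such block $\alpha$, of type $s$, we impose the relations
\begin{align}
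&y_{k,n}\text{ commutes with }A_n&&(k\ge0),\label{eq:R1}\\
&y_{0,n}=U_n(y_{0,n+1}),\label{eq:R2}\\
&y_{k,n}=W_{k,n}\prod_{i\le n,\ s^\frown i\in T}t_{\alpha(i,k,n)}&&(k\ge1).\label{eq:R3}
\end{align}
Sending all block generators to $e$ defines a retraction $\rho:\G_T\to H$. Thus $H$ embeds, $\G_T$ is nonamenable, and $y_{k,n}$ has level $n$. The group $\G_T$ is a quotient of one fixed countable group by a normal subgroup which depends on $T$ in a Borel way. Enumerating cosets, we may regard $T\mapsto\G_T$ as a Borel map into $\GG$.

In the discrete case (\ref{eq:R1}) is vacuous, and (\ref{eq:R2}) identifies the pairs $y_{0,n}$ of a block with each other. After this identification, any finite set of the relations (\ref{eq:R3}) can be used to eliminate their left sides. Hence $\G_T$ is a direct limit of free products of $H$ with free groups, and in particular it is torsion-free.

\begin{prop}\label{prop:betti}
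For every $T$, we have $\beta_1^{(2)}(\G_T)=0$ in the circle case and $\beta_1^{(2)}(\G_T)=\infty$ in the discrete case.
\end{prop}

\begin{proof}
Write $\G=\G_T$, and consider first the circle case. Let $b:\G\to\ell^2\G$ be a cocycle. The group $H$ is a product of two nonamenable groups, each of which has spectral gap on $\ell^2\G$. For commuting $g,g'$ we have $(1-g)b(g')=(1-g')b(g)$, so $b$ is bounded on $H$. After subtracting a coboundary we may assume that $b|_H=0$.

Then $b(y_{k,n})$ is $A_n$-invariant, and the $A_n$-invariant vectors have $L\G$-dimension $m^{-n}$. By (\ref{eq:R2}), for each $N>n$ the pair $b(y_{0,n})$ is the image of $b(y_{0,N})$ under a matrix over $\Z\G$. It therefore generates a right $L\G$-module of dimension at most $2m^{-N}$. Letting $N\to\infty$ shows that $b$ vanishes on the zeroth chain of every block, and in particular on all outputs. The same argument with (\ref{eq:R3}) and induction on $k$ gives $b=0$. Thus $H^1(\G,\ell^2\G)=0$.

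In the discrete case we use the formula $\beta_1^{(2)}(\G)=\dim H^1(\G,\UU\G)$, where $\UU\G$ is the algebra of operators affiliated with $L\G$ \cite[Theorem 2.2]{PT}. Set $b=0$ on $H$, on the zeroth chain of the root, and on all other blocks. In the equation obtained from (\ref{eq:R3}), the coefficient of $b(y_{k,n+1})$ is a sum of elements $p_j$ which freely generate a free group, since their images under $\rho$ do. Nonzero elements of the group algebra of a free group are invertible as affiliated operators \cite{Li}. We may therefore prescribe $b(y_{k,0})$ arbitrarily for all $k\ge1$ and solve for $b(y_{k,n+1})$ recursively. So the cocycles have infinite dimension, while the coboundaries have dimension at most $1$.
\end{proof}

\section{Well-foundedness and superrigidity}

\begin{thm}\label{thm:rigid}
Suppose that $T$ is well-founded. In the circle case every $\T$-valued cocycle for the Bernoulli shift of $\G_T$ untwists. In the discrete case every cocycle with countable target untwists.
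\end{thm}

\begin{proof}
We may assume that the cocycle $w$ is normalized. We show that $w_y$ is constant for every block generator $y$, which implies that $w$ is a homomorphism. We abbreviate $d_\tau(w_y)$ to $d_\tau(y)$, taking the maximum when $y$ is a pair.

We use transfinite induction on the rank in $T$ of the type of a block. So fix a block of level $\ell$, and assume that $w$ is constant on the outputs of its children. We also use induction on $k$. Let $k\ge0$, and assume that $w$ is constant on the chains of index less than $k$. Then (\ref{eq:word}), together with (\ref{eq:R2}) or (\ref{eq:R3}), gives
\begin{equation}\label{eq:upper}
d_\tau(y_{k,n})\le L_{k,n}\,d_\tau(y_{k,n+1}).
\end{equation}

Now consider the chain of index $k+1$. By (\ref{eq:R3}) we have $d_\tau(y_{k+1,n})=d_\tau(W_{k+1,n})$. The constant $\kappa$ of Corollary \ref{cor:gap} is the same for all the words $W_{k+1,n}$: in the circle case it is absolute, and in the discrete case these words have the same multiplicity. Choose $\tau_0>0$ such that $d_\tau(y_{k+1,\ell})<\kappa$ for all $\tau\le\tau_0$. Applying Corollary \ref{cor:gap} successively for $n=\ell,\ell+1,\dots$, we find that on $[0,\tau_0]$
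$$
\max\{d_\tau(y_{k+1,n+1}),\,d_\tau(y_{k,n+1})\}\le\frac{d_\tau(y_{k+1,n})}{2L_{k,n}}<\kappa.
$$
Hence $d_{\tau_0}(y_{k,N})\le\kappa\prod_{\ell\le j<N}(2L_{k,j})^{-1}$ for all $N>\ell$. Combining this with (\ref{eq:upper}) gives $d_{\tau_0}(y_{k,n})\le2^{\ell-N}\kappa$ for all $N>n$. Thus $d_{\tau_0}(y_{k,n})=0$, and $w$ is constant on the $k$th chain.
\end{proof}

For the converse, fix an infinite branch of $T$. Call a block \textbf{active} if its type lies on the branch. For an active block $\alpha$ of type $s$, let $i(\alpha)$ be the index for which $s^\frown i(\alpha)$ lies on the branch. The children of an inactive block are inactive. The relation (\ref{eq:R3}) for an active block contains exactly one active output on its right side if $n\ge i(\alpha)$, and none otherwise.

\begin{thm}\label{thm:flexcircle}
In the circle case, if $T$ has an infinite branch then the Bernoulli shift of $\G_T$ has a $\T$-valued cocycle which does not untwist.
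\end{thm}

\begin{proof}
We set $w=0$ on $H$ and on all inactive blocks. On the active blocks we choose values $w_{y_{k,n}}\in M_n$ which satisfy the linear equations obtained from (\ref{eq:R2}) and (\ref{eq:R3}). Since the equations from (\ref{eq:R1}) say only that these values are $A_n$-invariant, this will define a cocycle on $\G_T$.

\emph{The zeroth chain.} Consider a block of level $\ell$ and precision $\eta$. We claim that for any \emph{demand} $f\in M_\ell$, the equations from (\ref{eq:R2}) have a solution whose output is within $\eta$ of $f$. Put $f_\ell=(f,0)$, and choose $f_{n+1}\in M_{n+1}^2$ recursively with $\|\partial U_n(f_{n+1})-f_n\|\le\eta_n$. By the choice of $\eta_n$, the limits
$$
w_{y_{0,n}}=\lim_{N\to\infty}\partial U_n\circ\dots\circ\partial U_{N-1}(f_N)
$$
exist and satisfy $\|w_{y_{0,\ell}}-f_\ell\|\le\eta$. They clearly solve the equations.

\emph{The other chains.} Let $\alpha$ be an active block whose chains of index less than $k$ have been given values, where $k\ge1$, and put $i=i(\alpha)$. The equation from (\ref{eq:R3}) has the form
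$$
w_{y_{k,n}}=D_n(w_{y_{k,n+1}})+e_n.
$$
Here $D_n:M_{n+1}\to M_n$ is a sum of $L_{k,n}$ translations. For $n<i$ the term $e_n$ is an element $c_n\in M_n$ which is already determined by the chain of index $k-1$. For $n\ge i$ we have $e_n=c_n+\sigma_{g_n}(w_t)$, where $t=t_{\alpha(i,k,n)}$ and $g_n\in\G_T$ commutes with $A_n$.

For each $n\ge\max(i,\ell)$, solve the zeroth chain of the child $\alpha(i,k,n)$ with demand $-\sigma_{g_n}^{-1}(c_n)$. This determines $e_n$, and gives $\|e_n\|\le2^{-n}\prod_{\ell\le j<n}L_{k,j}^{-1}$. Therefore the series
$$
w_{y_{k,n}}=\sum_{N\ge n}D_n\circ\dots\circ D_{N-1}(e_N)
$$
converges in $M_n$, and it solves the equations for the $k$th chain.

Thus, once the zeroth chain of an active block is given, induction on $k$ determines its other chains and the zeroth chains of all its active children. Starting from the root, every active block is reached after finitely many generations.

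We give the root a demand which is uniformly distributed on $\T$. Its distance from every constant is $12^{-1/2}>1/4$, so $w$ is not constant on the output of the root. Suppose that $w_g=\varphi(g)+\sigma_g(u)-u$ for all $g$. Since $w|_H=0$, weak mixing implies that $u$ is constant. Then every $w_g$ is constant, a contradiction.
\end{proof}

\begin{thm}\label{thm:flexdiscrete}
In the discrete case, if $T$ has an infinite branch then $\G_T\cong\G'*\Z$ for some group $\G'$, and the Bernoulli shift of $\G_T$ is not OE-superrigid.
\end{thm}

\begin{proof}
Identify the pairs $y_{0,n}$ in each block. In an active block $\alpha$, with $i=i(\alpha)$, use (\ref{eq:R3}) to eliminate $y_{k,n}$ when $n<i$, and to eliminate $t_{\alpha(i,k,n)}$ when $n\ge i$. Each of these relations eliminates a different generator.

The rewriting terminates. Indeed, an eliminated $y_{k,n}$ is expressed through generators of the same block with larger second index, and through inactive outputs. An eliminated output is expressed through generators of its parent and inactive outputs.

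The remaining relations involve only $H$ and inactive blocks. Hence the surviving generators of active blocks freely generate a free factor of $\G_T$. The output $t$ of the root is one of them, so $\G_T=\G'*\langle t\rangle$.

The element $t$ acts freely and ergodically on $X$. By Dye's theorem \cite{Dy}, its orbits are those of a free measure-preserving action of $\Lambda=\bigoplus_\N\Z/2\Z$. The resulting action of $\G'*\Lambda$ has the same orbits as $\G_T$. It is free, because at almost every point a reduced word of $\G'*\Lambda$ acts as a reduced word of $\G'*\langle t\rangle$. Since $\G_T$ is torsion-free and $\G'*\Lambda$ is not, the two actions are not conjugate.
\end{proof}

We end by deducing the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:circle}]
Combine Proposition \ref{prop:betti} with Theorems \ref{thm:rigid} and \ref{thm:flexcircle}.
\end{proof}

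\begin{proof}[Proof of Theorem \ref{thm:discrete}]
The Betti number is given by Proposition \ref{prop:betti}, and (1) implies (2) by Theorem \ref{thm:rigid}. A free mixing action of a group without nontrivial finite normal subgroups is OE-superrigid if it is cocycle superrigid for countable targets \cite[Theorem 5.6]{Po07}. So (2) implies (3), and (3) implies (1) by Theorem \ref{thm:flexdiscrete}.

It is clear that (4) implies (3). For the converse we use the main theorem of \cite{Zh}: for the Bernoulli shift of any countable nonamenable group, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\G$ up to unitary conjugacy. By Singer's theorem \cite{Si}, any free ergodic action with an isomorphic crossed product is then orbit equivalent to the Bernoulli shift. This is the only place where \cite{Zh} is used.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:ufin}]
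By Theorems \ref{thm:circle} and \ref{thm:discrete}, the set of well-founded trees is a Borel preimage of each of the four sets, so all four are coanalytic-hard. The first two are coanalytic by Lemma \ref{lem:coanalytic}.

For the corollary, take the groups of Theorem \ref{thm:circle}. The set $\{T:\G_T\in\mathcal B\}$ is Borel and contains all well-founded trees. It must therefore contain a tree $T$ with an infinite branch. As $\T\in\UU_{\rm fin}$, the group $\G_T$ has the required properties.
\end{proof}

\end{document}
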